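\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry}
\usepackage{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}
\newtheorem{question}[proposition]{Question}
\numberwithin{equation}{section}

\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\hvol}{\widehat{\operatorname{vol}}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Frac}{\operatorname{Frac}}
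\newcommand{\Newt}{\operatorname{Newt}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}

\title{K-stability of general hypersurfaces in toric Fano varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $V$ be a toric Fano variety of dimension $n$ with $-K_V\sim rH$, and let $2\leq d<r$. We prove that a general member of $|dH|$ is K-semistable if and only if $\delta(V)\geq \frac{(n+1)(r-d)}{nr}$. In particular, K-semistability passes from $V$ to these hypersurfaces. If $V$ is a K\"ahler--Einstein manifold and $d\geq 3$, they are K-stable. The proof rests on a formula for the normalized volume of certain hypersurface singularities in terms of the Newton polytope.
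\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

All varieties in this paper are defined over $\bC$.

We study the Bertini problem for K-stability: if $V$ is a K-semistable Fano variety with $-K_V\sim rH$ and $|H|$ base point free, is a general Fano hypersurface $X\in |dH|$ K-semistable? For $d=1$ the answer is no, since a smooth hyperplane section of $\mathrm{Gr}(2,5)$ is K-unstable \cite{Fuj17}. For $V=\bP^n$ the answer is yes, because Fermat hypersurfaces are K\"ahler--Einstein \cite{Tia00, AGP06}. The problem list \cite{XZ26} raises the corresponding questions for complete intersections and for weighted hypersurfaces. General complete intersections in $\bP^n$, and certain smooth weighted ones, are treated in \cite{CDG26}. For weighted hypersurfaces see also \cite{LST22, CFST26}.

We solve the problem for every toric $V$ and every $d\geq 2$. The ambient variety need not be K-semistable, and we determine exactly how unstable it may be.

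\begin{theorem}\label{thm: main1}{\rm (= Theorem \ref{thm: kss})}
Let $V$ be a toric Fano variety of dimension $n\geq 2$, and let $H$ be an ample Cartier divisor with $-K_V\sim rH$. For $2\leq d<r$, a general member of $|dH|$ is K-semistable if and only if
$$\delta(V)\geq \frac{(n+1)(r-d)}{nr}.$$
\end{theorem}

\begin{theorem}\label{thm: main2}{\rm (= Theorem \ref{thm: ks})}
Suppose moreover that $V$ is smooth, $d\geq 3$, and the inequality is strict. Then a general member of $|dH|$ is K-stable, so it admits a K\"ahler--Einstein metric.
\end{theorem}

Since $r\leq n+1$, the right hand side is less than $1$. Hence the strict inequality holds whenever $V$ is K-semistable. Quadrics in $\bP^n$ show that Theorem \ref{thm: main2} needs $d\geq 3$.

Both theorems come from a local statement. Let $Y=\Spec\bC[\sigma^\vee\cap M]$ be a Gorenstein toric cone of dimension $n+1$ with vertex $o$. A vector $\xi$ in the interior of $\sigma$ defines a toric valuation, with log discrepancy $A(\xi)$ and volume $\vol(\xi)$.

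\begin{theorem}\label{thm: main3}{\rm (= Theorem \ref{thm: formula})}
Let $f=\sum c_u\chi^u$ be homogeneous for a positive toric grading of $Y$. Suppose that the exponents $u$ lie in $kM$ for some $k\geq 2$, that the coefficients $c_u$ are algebraically independent over $\bQ$, and that $C=\{f=0\}$ is klt. Then
$$\hvol(o,C)=\min_{\xi\in\mathrm{int}(\sigma)}\ \bigl(A(\xi)-\xi(f)\bigr)^n\cdot\xi(f)\cdot\vol(\xi).$$
\end{theorem}

The right hand side depends only on the Newton polytope of $f$. It follows that $C$ is K-semistable exactly when this polytope contains an explicit point (Corollary \ref{cor: criterion}). For toric singularities themselves, the reduction to toric valuations is in \cite{Blu18}, and the resulting minimization problem goes back to \cite{MSY06}.

Here is the outline of the proof. We extend the minimizing valuation from $C$ to $Y$, with a free parameter $s$ measuring the order of $f$. As in the treatment of Fermat hypersurfaces in \cite{Tia00, AGP06, LST22}, we divide by the group of $k$-torsion points of the torus. This gives the required estimate provided that $s$ can be taken small enough. To see that it can, we differentiate with respect to the coefficients of $f$, a device familiar from \cite{EKL95}. An obstruction to decreasing $s$ then produces locally nilpotent derivations which contradict the K-semistability of the stable degeneration of $C$.

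We do not solve the Bertini problem for non-toric $V$, and we make no claim about special smooth members of $|dH|$.

\section{Preliminaries}

We follow \cite{KM98} for singularities of pairs. Fano varieties are assumed to be klt.

\subsection{K-stability and normalized volumes}

For a prime divisor $E$ over a Fano variety $X$, let $A_X(E)$ be its log discrepancy and $S_X(E)$ its expected vanishing order with respect to $-K_X$. Put $\beta(E)=A_X(E)-S_X(E)$ and $\delta(X)=\inf_E A_X(E)/S_X(E)$. Then $X$ is K-semistable if and only if $\delta(X)\geq 1$, see \cite{Li17, Fuj19, BJ20}.

Let $o\in C$ be a klt singularity of dimension $n$. For a valuation $v$ centered at $o$ we write $\fa_\lambda(v)=\{g\mid v(g)\geq\lambda\}$ and $\hvol(v)=A_C(v)^n\vol(v)$. The infimum of $\hvol(v)$ is denoted by $\hvol(o,C)$.

\begin{theorem}{\rm (\cite{Blu18, LX18, Xu20, XZ21, XZ25})}\label{thm: sdc}
The function $\hvol$ has a minimizer $v$, which is quasi-monomial and unique up to scaling. The ring $\gr_v\mO_{C,o}$ is finitely generated, its spectrum is klt, and the valuation given by the grading minimizes $\hvol$ on this spectrum.
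\end{theorem}

\begin{remark}\label{rmk: facts}
Let $X$ be a Fano variety with $-K_X$ a positive multiple of a Cartier divisor $H$, and let $C=\Spec\bigoplus_m H^0(X,mH)$. The following facts will be used.
\begin{enumerate}
\item $X$ is K-semistable if and only if the valuation $\deg$ minimizes $\hvol$ on $C$. For a divisor $E$ over $X$, the derivative of $\hvol(\deg+\epsilon\ord_E)$ at $\epsilon=0$ is a positive multiple of $\beta(E)$, see \cite{Li17, LX20}.
\item If $X$ is K-semistable and $E$ induces a special test configuration with $\beta(E)=0$, then the central fiber is K-semistable \cite{LWX21}. If no such $E$ is invariant under a given finite subgroup of $\Aut(X)$, then $X$ is K-polystable \cite{LZ22, Zhu21}.
\item A K-polystable Fano variety has reductive automorphism group \cite{ABHX20}. K-semistability and K-stability are open in $\bQ$-Gorenstein families \cite{Xu20, BLX22, LXZ22}.
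\end{enumerate}
\end{remark}

\begin{lemma}\label{lem: upper}
Let $o\in Z$ be a normal Gorenstein germ of dimension $n+1$, and let $o\in W=\{F=0\}$ be a klt Cartier divisor. For every quasi-monomial valuation $w$ of $Z$ centered at $o$ we have $A_Z(w)>w(F)$ and
$$\hvol(o,W)\leq \Phi_{Z,F}(w):=\bigl(A_Z(w)-w(F)\bigr)^n\cdot w(F)\cdot\vol(w).$$
If $Z$ is a cone, $F$ is homogeneous and $w$ is given by the grading, then $\Phi_{Z,F}(w)$ is the normalized volume of the induced grading of $W$.
\end{lemma}

\begin{proof}
Put $t=w(F)$ and $\fb_\lambda=\fa_\lambda(w)\mO_W$. By inversion of adjunction, $(Z,W)$ is plt and $\lct(W;\fb_\lambda)\leq (A_Z(w)-t)/\lambda$. Since $(\fa_\lambda(w):F)=\fa_{\lambda-t}(w)$, we have
$$\ell(\mO_Z/\fa_\lambda(w))=\sum_{j\geq 0}\ell(\mO_W/\fb_{\lambda-jt}).$$
By \cite{Cut13}, this gives $\mult(\fb_\lambda)/\lambda^n\to t\vol(w)$. The inequality now follows from $\hvol(o,W)\leq\lct(\fb_\lambda)^n\mult(\fb_\lambda)$, see \cite{Liu18}. In the graded case the $\fb_\lambda$ are the valuation ideals of the grading of $W$, whose log discrepancy is $A_Z(w)-t$ by adjunction.
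\end{proof}

\subsection{Derivations}

Let $L$ be a function field of transcendence degree $p$ over $\bC$, and let $w$ be a quasi-monomial valuation of $L$. Equivalently, $\gr_wL$ has transcendence degree $p$. We call $y_1,\dots,y_p\in L$ \emph{coordinates for $w$} if their initial forms are algebraically independent. We write $\dlog y=\dlog y_1\wedge\dots\wedge\dlog y_p$.

Our derivations of $L$ map $\bC$ into $\bC$, but they need not be $\bC$-linear. The \emph{weight} of a derivation $\theta$ is $\wt_w(\theta)=\inf_{g\neq 0}w(\theta g/g)$.

\begin{lemma}\label{lem: derivations}
Let $y_1,\dots,y_p$ be coordinates for $w$, let $\theta\neq0$ be a derivation, and let $\omega\neq0$ be a rational $p$-form.
\begin{enumerate}
\item The weight of $\theta$ is finite and attained. Hence $\theta$ induces a nonzero homogeneous derivation $\ini(\theta)$ of $\gr_wL$.
\item We have $\wt_w(\theta)\geq\min\{0,\min_i w(\theta y_i/y_i)\}$. If $\theta$ is $\bC$-linear, then $\wt_w(\theta)=\min_iw(\theta y_i/y_i)$.
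\item The number $A_\omega(w):=w(\omega/\dlog y)$ is independent of the coordinates, and $w(\dlog g/\omega)\geq-A_\omega(w)$ for all $g_1,\dots,g_p\in L^*$. If $\omega$ generates the canonical sheaf of a normal model at the center of $w$, then $A_\omega(w)$ is the log discrepancy on that model.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $w$ as a monomial valuation in the parameters $z_i$ of a regular local ring $\mO$ essentially of finite type. Then $\theta(\mO)$ lies in a fractional ideal, so $w(\theta g)$ has a minimum on $\mO$. As $g$ or $1+g$ is a unit, the minimum is attained at a unit. The valuation ideals of $\mO$ are generated by monomials in the $z_i$. By the Leibniz rule, $\wt_w(\theta)$ is the least of this minimum and the numbers $w(\theta z_i/z_i)$.

(2) If the weight were smaller than asserted, $\ini(\theta)$ would kill $\bC$ and all $\ini(y_i)$. It would then vanish, as $\gr_wL$ is algebraic over the ring they generate.

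(3) By (2), each $y_i\partial/\partial y_i$ has weight zero. Thus $w(\dlog g/\dlog y)\geq 0$, with equality by symmetry when the $g_i$ are coordinates. For the last claim, complete the $z_i$ to coordinates by units.
\end{proof}

\subsection{Toric cones}\label{sec: toric}

Let $M$ and $N$ be dual lattices of rank $n+1\geq 3$, and let $\sigma\subset N_\bR$ be a strictly convex rational cone of full dimension. Put $\mathcal S=\bC[\sigma^\vee\cap M]$ and $Y=\Spec \mathcal S$. Let $\Omega$ be an invariant volume form on the torus. We assume that $Y$ is Gorenstein, so that $K_Y$ is generated by $\chi^{m_0}\Omega$ for some $m_0\in M$. For $\xi\in\mathrm{int}(\sigma)$ we have
$$A(\xi)=\langle\xi,m_0\rangle,\qquad \vol(\xi)=\int_{\sigma^\vee}e^{-\langle\xi,x\rangle}dx.$$
The \emph{toric part} of a valuation $w$ is the vector $\xi\in N_\bR$ with $\langle\xi,m\rangle=w(\chi^m)$.

Fix $k\geq 2$, and let $G=\mathrm{Hom}(M/kM,\bC^*)$ be the $k$-torsion of the torus. The next lemma applies the degeneration to monomial ideals of \cite{Mus02, Blu18} to $Y/G$.

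\begin{lemma}\label{lem: toric}
Let $w$ be a $G$-invariant quasi-monomial valuation centered at $o\in Y$, with toric part $\xi$. Then there is $\xi'\in\xi+\sigma$ such that
$$A(\xi')\leq A(\xi)+\tfrac1kA_\Omega(w)\qquad\text{and}\qquad\vol(\xi')\leq\vol(w).$$
\end{lemma}

\begin{proof}
Let $w'$ be the restriction of $w$ to $\mathcal S'=\bC[\sigma^\vee\cap kM]$. The canonical sheaf of $\Spec \mathcal S'$ is generated by $\chi^{km_0}\Omega$. Coordinates for $w$ can be chosen in $\mathcal S'$, as $k$-th powers of $G$-eigenvectors. Hence $w'$ has log discrepancy $kA(\xi)+A_\Omega(w)$.

Choose representatives $u_i\in\sigma^\vee$ of $M/kM$. Since $\fa_\lambda(w)$ is $G$-stable, its colength is at least the sum of the colengths of the ideals $\fa_{\lambda-\langle\xi,u_i\rangle}(w')$. Thus $k^{n+1}\vol(w')\leq\vol(w)$.

Let $\fc_\lambda\subset \mathcal S'$ be the initial ideal of $\fa_\lambda(w')$ for a monomial order. It has the same colength, and its log canonical threshold is no larger. This threshold is computed by a toric valuation. So there is $\xi_\lambda\in\sigma$ with
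$$\xi_\lambda(\fc_\lambda)=\lambda,\qquad kA(\xi_\lambda)\leq kA(\xi)+A_\Omega(w).$$
The $\xi_\lambda$ are bounded. Let $\xi'$ be a limit point as $\lambda\to\infty$. For $0\neq u\in\sigma^\vee\cap kM$, the ideal $\fc_\lambda$ contains $\chi^{\lceil\lambda/\langle\xi,u\rangle\rceil u}$, so $\langle\xi',u\rangle\geq\langle\xi,u\rangle$. Therefore $\xi'\in\xi+\sigma$. No monomial of $\xi_\lambda$-weight less than $\lambda$ lies in $\fc_\lambda$. Counting these monomials gives $k^{-n-1}\vol(\xi')\leq\vol(w')$.
\end{proof}

\section{Extension of valuations I}\label{sec: I}

In this section and the next we use the notation of Section \ref{sec: toric}. Fix $\xi_1\in N\cap\mathrm{int}(\sigma)$, and write $\deg$ for the grading it defines. Let
$$f=\sum_{u\in\Gamma}c_u\chi^u,\qquad \Gamma\subset\sigma^\vee\cap kM,$$
be homogeneous of positive degree, with coefficients algebraically independent over $\bQ$. We assume that $C=\Spec R$ is klt, where $R=\mathcal S/(f)$. Then $C$ is integral and $f$ is not a monomial, so $C$ meets the torus. The group $G\times\bC^*$ acts on $C$.

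\begin{definition}
Let $v$ be a $(G\times\bC^*)$-invariant quasi-monomial valuation centered at $o\in C$, with $A_C(v)=n$. Suppose that $R_0=\gr_vR$ is finitely generated and $C_0=\Spec R_0$ is klt. We say that $v$ is
\begin{itemize}
\item of \emph{type I} if the grading by $v$ minimizes $\hvol$ on $C_0$;
\item of \emph{type II} if $k\geq 3$ and the grading by $\deg$ minimizes $\hvol$ on $C_0$.
\end{itemize}
\end{definition}

Fix such a valuation $v$, with toric part $\xi\in\mathrm{int}(\sigma)$. Put
$$a=\xi(f)=\min_{u\in\Gamma}\langle\xi,u\rangle,\qquad \Gamma_\xi=\{u\in\Gamma\mid\langle\xi,u\rangle=a\},\qquad \alpha=A_C(v)-A(\xi)+a.$$
An element $\eta\in N$ acts on $\mathcal S$ as the derivation $\chi^m\mapsto\langle\eta,m\rangle\chi^m$. If $\eta$ is primitive, we choose a basis $m_1,\dots,m_n$ of $\eta^\perp\cap M$ and put $\Omega_\eta=\bigwedge_j\dlog\chi^{m_j}$. Up to a nonzero constant, which we ignore, $\iota_\eta\Omega=\Omega_\eta$ and $df\wedge\Omega_\eta=(\eta f)\Omega$.

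\begin{lemma}\label{lem: eta}
\begin{enumerate}
\item The set $\Gamma_\xi$ has at least two elements. For distinct $u,u'\in\Gamma_\xi$, the initial forms of $\chi^u$ and $\chi^{u'}$ in $R_0$ are not proportional.
\item There is a primitive $\eta\in N$ with $v(\eta f)=a$. Moreover $\alpha=A_{\Omega_\eta|_C}(v)\geq 0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The first claim holds because $f=0$ on $C$. Write $u-u'$ as a multiple of a primitive $m\in M$. If the initial forms were proportional, the residue of $\chi^m$ would be a nonzero constant. This is impossible, since $v$ is $G$-invariant and $G$ scales $\chi^m$ nontrivially.

(2) Fix $u\in\Gamma_\xi$ and put $g=\sum_{u'\in\Gamma_\xi}c_{u'}\chi^{u'-u}$. The residues of the characters define a point of $\{g=0\}\subset\Spec\bC[\xi^\perp\cap M]$. By Bertini's theorem and the choice of the coefficients, this hypersurface is smooth. So $\eta g$ is nonzero at the point for some $\eta$ in a basis of $N$, which means $v(\eta f)=a$.

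The residue of $\chi^{m_0}\Omega/f$ is $\chi^{m_0}\Omega_\eta/(\eta f)$, and it generates $K_C$. This gives the formula for $\alpha$. We have $\alpha\geq0$ by Lemma \ref{lem: derivations}(3).
\end{proof}

Fix $\eta$ as in the lemma. For $s>0$ and $g\in \mathcal S$, define
$$w_s(g)=\min_{j\geq0}\ \bigl(v(\eta^jg|_C)+js\bigr).$$
The ring homomorphism $\mathcal S\to R[[\tau]]$, $g\mapsto\sum_j(\eta^jg|_C)\tau^j/j!$, is injective because $\eta f|_C\neq 0$. The function $w_s$ is the pullback of the Gauss extension of $v$ with $\tau$ of value $s$. Hence $w_s$ is a $(G\times\bC^*)$-invariant valuation centered at $o\in Y$, with toric part $\xi$, and
$$B_s:=\gr_{w_s}\mathcal S\subset R_0[\tau].$$
We have $w_s(\eta f)=a$ and $w_s(f)=a+s$. The initial forms of $\eta f$ and of all monomials lie in $R_0$. Writing $e=\ini(\eta f)$, we have $F:=\ini(f)=e\tau$. The derivation $\eta$ has weight $-s$, and its initial form is $\partial_\tau$.

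\begin{definition}
We call $s$ \emph{admissible} if the map $B_s\to R_0$ given by $\tau=0$ is surjective.
\end{definition}

\begin{lemma}\label{lem: admissible}
Either every $s>0$ is admissible, or the admissible numbers form an interval $[s_0,\infty)$ with $s_0>0$. In the second case $R_0\not\subset B_{s_0}$.
\end{lemma}

\begin{proof}
Take finitely many bihomogeneous generators of $R_0$. Let $\bar g$ be one of them, of degree $m$ and value $\lambda$. For a lift $g\in \mathcal S_m$ of $\bar g$, put
$$s(g)=\max\Bigl\{0,\ \sup_{j\geq1}\frac{\lambda-v(\eta^jg|_C)}{j}\Bigr\}.$$
Then $\bar g$ is in the image of $B_s$ if and only if some lift has $s(g)\leq s$. It lies in $B_s$ if and only if some lift has $s(g)<s$. As $v$ takes finitely many values on $R_m$, the numbers $s(g)$ accumulate only at $0$. The lemma follows, with $s_0=\max_{\bar g}\inf_gs(g)$.
\end{proof}

\begin{lemma}\label{lem: extension}
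Let $s$ be admissible. Then $Y_0=\Spec B_s$ is a normal Gorenstein variety, and $B_s/(F)=R_0$. The valuation $w_s$ is quasi-monomial, and
$$\vol(w_s)=\frac{\vol(v)}{a+s},\qquad A_\Omega(w_s)\leq\alpha+s.$$
\end{lemma}

\begin{proof}
Lift a bihomogeneous basis of $R_0$ to $B_s$ and multiply the lifts by the powers of $F$. Comparing the lowest powers of $\tau$ shows that these products are linearly independent. They form a basis, because $B_s$, $\mathcal S$ and the polynomial ring $R_0[F]$ have the same Hilbert series for $\deg$. Hence $B_s/(F)=R_0$, and $B_s$ is a finitely generated domain of dimension $n+1$. It follows that $w_s$ is quasi-monomial, with the stated volume.

Since $R_0$ is normal and Cohen--Macaulay, so is the graded ring $B_s$. A graded Cohen--Macaulay domain with the Hilbert series of a Gorenstein ring is Gorenstein \cite{Sta78}.

For $g_0,\dots,g_n\in \mathcal S$ write $dg_0\wedge\dots\wedge dg_n=J\Omega$. Contract with $\eta$ and restrict to $C$ to get
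$$J\,\Omega_\eta|_C=\sum_i(-1)^i(\eta g_i)\bigwedge_{l\neq i}dg_l\big|_C.$$
By Lemma \ref{lem: derivations}(3), $v(J|_C)\geq\sum_iw_s(g_i)-s-\alpha$. Since $\eta$ preserves $\Omega$, the function $\eta^jJ$ is a sum of Jacobians of tuples $(\eta^{j_i}g_i)$ with $\sum j_i=j$. Applying the estimate to these tuples gives
$$w_s(J)\geq\sum_iw_s(g_i)-s-\alpha.$$
When the $g_i$ are coordinates for $w_s$, this says $A_\Omega(w_s)\leq\alpha+s$.
\end{proof}

\section{Extension of valuations II}

The aim of this section is to show that every $s>\alpha$ is admissible. We first record what the semistability of $C_0$ says about $Y_0$.

Let $s$ be admissible, and write $B=B_s=\bigoplus_\gamma B_\gamma$ for the bigrading by $\deg$ and $w_s$. Let $\omega$ be a bihomogeneous generator of the canonical module of $B$. We keep the notation $\chi^u$ for the initial forms of monomials. In type I let $\varphi$ be the grading of $B$ by $w_s$. In type II let $\varphi$ be the multiple of $\deg$ with log discrepancy $n$ on $C_0$. In both cases $\varphi$ induces a minimizer on $C_0$ with log discrepancy $n$.

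For $h>0$ and a bigraded subspace $W\subset B$, put
$$Z_h=\sum_\gamma e^{-h\varphi(\gamma)}\dim B_\gamma,\qquad P_h(W)=\frac1{Z_h}\sum_\gamma e^{-h\varphi(\gamma)}\dim W_\gamma.$$
A \emph{test valuation} is a quasi-monomial valuation $\mu$ of $\Frac B$ that is invariant under the torus of the bigrading, has $\mu(F)=0$, and satisfies $|\mu(g)|\leq\mathrm{const}\cdot\varphi(g)$ for all nonzero bihomogeneous $g\in B$. It need not have a center on $Y_0$. Choose bases $\mathcal B_\gamma$ of $B_\gamma$ compatible with the filtration defined by $\mu$, and put
$$S(\mu)=\lim_{h\to0}\frac h{Z_h}\sum_\gamma e^{-h\varphi(\gamma)}\sum_{g\in\mathcal B_\gamma}\mu(g).$$
Only finitely many such bounded quantities occur below. We take all limits along one sequence $h\to0$ on which they converge.

\begin{lemma}\label{lem: test}
Every test valuation satisfies $A_\omega(\mu)\geq S(\mu)$.
\end{lemma}

\begin{proof}
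For small $\epsilon>0$, the formula $\mu_\epsilon(\sum g_\gamma)=\min_\gamma(\varphi(\gamma)+\epsilon\mu(g_\gamma))$ defines a valuation centered at the vertex of $Y_0$, and $\mu_\epsilon(F)=\varphi(F)$. Bihomogeneous coordinates for $\mu$ are coordinates for $\mu_\epsilon$. Hence
$$A_{Y_0}(\mu_\epsilon)-\mu_\epsilon(F)=n+\epsilon A_\omega(\mu).$$
The linear bound on $\mu$ gives
$$\vol(\mu_\epsilon)=\lim_{h\to0}h^{n+1}\sum_\gamma\sum_{g\in\mathcal B_\gamma}e^{-h\mu_\epsilon(g)}=\vol(\varphi)\bigl(1-\epsilon S(\mu)+O(\epsilon^2)\bigr).$$
By Lemma \ref{lem: upper}, $\Phi_{Y_0,F}(\mu_\epsilon)\geq\hvol(o,C_0)=\Phi_{Y_0,F}(\varphi)$. Compare the terms of first order in $\epsilon$.
\end{proof}

Let $u\in\Gamma_\xi$, and let $D$ be a component of $\{\chi^u=0\}\subset Y_0$. Then $D\neq C_0$, so $\ord_D$ is a test valuation. We write $S(D)$ for $S(\ord_D)$. Since $\chi^u$ is a $k$-th power, $\ord_D(\chi^u)\geq k$. The ideal $\chi^{ju}B$ has measure $P_h(\chi^{ju}B)=e^{-hj\varphi(\chi^u)}$, and therefore
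\begin{equation}\label{eq: lich}
0<\frac{k}{\varphi(\chi^u)}\leq S(D)\leq1.
\end{equation}
In type I this gives $a\geq k$, which is the Lichnerowicz bound of \cite{GMSY07}.

\begin{proposition}\label{prop: wall}
Every $s>\alpha$ is admissible.
\end{proposition}

\begin{proof}
Suppose not. Then the number $s_0$ of Lemma \ref{lem: admissible} exceeds $\alpha$. We take $s=s_0$, write $w=w_s$, and reach a contradiction in four steps. Put $\zeta=e^{-1}\partial_\tau$. This is a bihomogeneous derivation of $\Frac B$ which kills all monomials and satisfies $\zeta F=1$.

\medskip
\textit{Step 1}. We show that $\theta_u:=\chi^u\zeta$ is a locally nilpotent derivation of $B$ for each $u\in\Gamma_\xi$.

Choose a derivation $\partial$ of the field $\bC$ with $\partial c_u=1$ and $\partial c_{u'}=0$ for $u'\neq u$. Extend it to $\mathcal S$ by letting it kill the monomials, so that $\partial f=\chi^u$. Then
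$$\Xi=\partial-\frac{\chi^u}{\eta f}\,\eta$$
kills $f$ and $\chi^{m_1},\dots,\chi^{m_n}$.

Choose coordinates $y_0=f,y_1,\dots,y_n$ for $w$. Let $\partial_0$ be the extension of $\partial|_\bC$ that kills every $y_i$. Its weight is nonnegative by Lemma \ref{lem: derivations}(2). Write $\Xi=\partial_0+\sum_{i\geq1}g_i\,y_i\partial/\partial y_i$. Evaluating on $\chi^{m_j}$ gives
$$\sum_{i\geq1}g_iM_{ij}=-\frac{\partial_0\chi^{m_j}}{\chi^{m_j}},\qquad\text{where } M_{ij}=\frac{y_i}{\chi^{m_j}}\frac{\partial\chi^{m_j}}{\partial y_i}.$$
The entries $M_{ij}$ and the right hand sides have nonnegative value. Moreover,
$$w(\det M)=w\Bigl(\frac{\dlog f\wedge\Omega_\eta}{\dlog y}\Bigr)=w\Bigl(\frac{\eta f}{f}\Bigr)+A_\Omega(w)\leq\alpha$$
by Lemma \ref{lem: extension}. Cramer's rule gives $w(g_i)\geq-\alpha$, so $\wt_w(\Xi)\geq-\alpha>-s$.

Hence $\partial$ has weight $-s$ and the same initial form as $(\chi^u/\eta f)\eta$, namely $\theta_u$. As $\partial$ preserves $\mathcal S$, the derivation $\theta_u$ preserves $B$. It lowers the grading by $w$, so it is locally nilpotent.

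\medskip
\textit{Step 2}. We construct a test valuation from a pole of $\zeta$.

If $\zeta$ preserved $B$, it would be locally nilpotent with $\zeta F=1$. Then $B=(B\cap R_0)[F]$, so $R_0\subset B$, contrary to Lemma \ref{lem: admissible}. As $B$ is normal, $\zeta$ has a pole along a prime divisor $D$.

Fix $u\in\Gamma_\xi$. Then $D$ is a component of $\{\chi^u=0\}$. Put $l=-\wt_{\ord_D}(\zeta)\geq1$. The action of the additive group defined by $\theta_u$ fixes $\chi^u$, so it preserves $D$. Consequently
$$\kappa:=\wt_{\ord_D}(\theta_u)=\ord_D(\chi^u)-l\geq0.$$
We have $B[1/\chi^u]=Q[F]$, where $Q$ is the kernel of $\zeta$. Define
$$\mu\Bigl(\sum q_jF^j\Bigr)=\min_j\ord_D(q_j),\qquad q_j\in Q.$$
Since $\ord_D(F)=0$, Taylor's formula gives $\mu(g)=\min_j\ord_D(\zeta^jg)$. Let $\nu(g)$ be the degree of $g$ as a polynomial in $F$. For $g\in B$ we obtain
\begin{equation}\label{eq: mu}
\ord_D(g)-l\,\nu(g)\leq\mu(g)\leq\ord_D(g).
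\end{equation}
For bihomogeneous $g$ we have $\nu(g)\leq w(g)/s$, by Step 1. So $\mu$ is a test valuation.

We claim that $A_\omega(\mu)=1-l$. Choose coordinates $z_1,\dots,z_n$ for the restriction of $\ord_D$ to $\Frac Q$, and write $\omega=q\dlog z\wedge dF$. Both $\omega$ and $\dlog z\wedge dF$ are invariant under the additive group, so $q\in\Frac Q$. Thus $A_\omega(\mu)=\ord_D(q)$. Now complete the $z_i$ by an element $z_0$ to coordinates for $\ord_D$. By Lemma \ref{lem: derivations}(2), $\ord_D(\zeta z_0/z_0)=-l$. Since
$$\dlog z\wedge\dlog z_0=\frac{\zeta z_0}{z_0}\dlog z\wedge dF,$$
we get $1=A_\omega(\ord_D)=\ord_D(q)+l$. This proves the claim.

\medskip
\textit{Step 3}. We estimate the average of $\nu$, namely
$$S(\nu):=\lim_{h\to0}h\sum_{j\geq1}\bigl(1-P_h(\ker\theta_u^j)\bigr).$$
Put $s'=s$ in type I and $s'=0$ in type II, so that $\theta_u$ lowers $\varphi$ by $s'$. Let $D'$ be a component of $\{\chi^u=0\}$ along which $\theta_u$ has weight $\kappa'\geq1$. Then $\theta_u^j$ embeds $B/\ker\theta_u^j$ into $\{\ord_{D'}\geq j\kappa'\}$. Hence
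\begin{equation}\label{eq: slide}
1-P_h(\ker\theta_u^j)\leq e^{-hjs'}P_h(\ord_{D'}\geq j\kappa'),\qquad\text{and so}\qquad S(\nu)\leq\frac{S(D')}{\kappa'}.
\end{equation}

Take $u'\in\Gamma_\xi$ different from $u$. By Lemma \ref{lem: eta}(1), the function $\chi^u/\chi^{u'}$ of degree zero is not constant. So it vanishes along some prime divisor $D'$, and the order is at least $k$ because the function is a $k$-th power. The derivation $\theta_{u'}$ kills $\chi^u$, so it has nonnegative weight along $D'$. Therefore $\theta_u=(\chi^u/\chi^{u'})\theta_{u'}$ has weight at least $k$ along $D'$. By \eqref{eq: lich} and \eqref{eq: slide},
$$S(\nu)\leq\frac1k\leq\frac12.$$

\medskip
\textit{Step 4}. Choose bases compatible with both $\ord_D$ and $\nu$. Then \eqref{eq: mu} and Lemma \ref{lem: test} give
$$1-l\geq S(\mu)\geq S(D)-l\,S(\nu).$$
If $l\geq2$, the right hand side is greater than $-l/2\geq1-l$, which is impossible. So $l=1$ and $S(\nu)\geq S(D)>0$. We now have $\kappa\geq k-1$, and we apply \eqref{eq: slide} to $D$ itself.

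In type II it gives $S(\nu)\leq S(D)/2$. In type I we use $P_h(\ord_D\geq j)\geq e^{-hja}$ and obtain
$$S(D)-S(\nu)\geq\lim_{h\to0}h\sum_{j\geq1}(1-e^{-hjs})e^{-hja}=\frac1a-\frac1{a+s}>0.$$
Both cases are contradictory.
\end{proof}

For $\xi'\in\mathrm{int}(\sigma)$ we abbreviate
$$\Phi(\xi')=\Phi_{Y,f}(\xi')=\bigl(A(\xi')-\xi'(f)\bigr)^n\,\xi'(f)\vol(\xi').$$

\begin{proposition}\label{prop: compare}
Suppose that $a\geq1$, which is automatic in type I. Then there is $\xi'\in\xi+\sigma$ with $A(\xi')\leq A(\xi)+\alpha$ and
$$\hvol(o,C)\leq\Phi(\xi')\leq\frac a{a+\alpha}\,\hvol(v).$$
\end{proposition}

\begin{proof}
For $s>\alpha$, apply Lemma \ref{lem: toric} to $w_s$, using Proposition \ref{prop: wall} and Lemma \ref{lem: extension}. Let $s$ decrease to $\alpha$. A limit point of the resulting vectors is some $\xi'\in\xi+\sigma$ with
$$A(\xi')\leq A(\xi)+\frac{2\alpha}k\leq A(\xi)+\alpha=n+a,\qquad\vol(\xi')\leq\frac{\vol(v)}{a+\alpha}.$$
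Put $x=\xi'(f)$, so that $a\leq x<A(\xi')$. Since $a\geq1$, the function $(n+a-x)^nx$ decreases on $[a,n+a]$. Hence $\Phi(\xi')\leq n^na\vol(v)/(a+\alpha)$. The other inequality is Lemma \ref{lem: upper}.
\end{proof}

\section{On Newton polytopes and toric Fano varieties}

\begin{theorem}\label{thm: formula}
For $f$ as in Section \ref{sec: I}, we have $\hvol(o,C)=\min_{\xi\in\mathrm{int}(\sigma)}\Phi(\xi)$.
\end{theorem}

\begin{proof}
Let $v$ be the minimizer with $A_C(v)=n$. By Theorem \ref{thm: sdc} it is unique, hence $(G\times\bC^*)$-invariant, and it is of type I. Apply Proposition \ref{prop: compare} and Lemma \ref{lem: upper}.
\end{proof}

Let $\xi_0$ be the multiple of $\xi_1$ with $A(\xi_0)-\xi_0(f)=n$. Put
$$t=\xi_0(f),\qquad b=\frac1{\vol(\xi_0)}\int_{\sigma^\vee}x\,e^{-\langle\xi_0,x\rangle}dx,\qquad \Newt(f)=\mathrm{conv}(\Gamma).$$
We call the cone $C$ \emph{K-semistable} if $\deg$ minimizes $\hvol$.

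\begin{corollary}\label{cor: criterion}
The cone $C$ is K-semistable if and only if $t>1$ and
$$\frac t{t-1}(m_0-b)\in\Newt(f).$$
\end{corollary}

\begin{proof}
By Theorem \ref{thm: formula}, $C$ is K-semistable if and only if $\xi_0$ minimizes $\Phi$. In that case $t\geq k$ by \eqref{eq: lich}, so we may assume $t>1$.

Take $\xi\in\mathrm{int}(\sigma)$ with $A(\xi)-\xi(f)=n$, and choose $u\in\Gamma$ with $\xi(f)=\langle\xi,u\rangle$. As $f$ is homogeneous, $\Phi(\xi')=n^n\langle\xi',u\rangle\vol(\xi')$ on the segment from $\xi_0$ to $\xi$. Integration by parts in the direction $u$ writes $\langle\xi',u\rangle\vol(\xi')$ as a nonnegative combination of the integrals of $e^{-\langle\xi',x\rangle}$ over the facets of $\sigma^\vee$. So $\Phi$ is convex on the segment. Since $\langle\xi_0,b\rangle=n+1$, its logarithmic derivative at $\xi_0$ is
\begin{equation}\label{eq: derivative}
\psi(\xi)=\langle\xi,m_0-b\rangle-\Bigl(1-\frac1t\Bigr)\min_{u\in\Gamma}\langle\xi,u\rangle.
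\end{equation}
The function $\psi$ is positively homogeneous and invariant under translation by $\bR\xi_0$. Hence $\xi_0$ minimizes $\Phi$ if and only if $\psi\geq0$ on $N_\bR$. This is the stated condition.
\end{proof}

\begin{theorem}\label{thm: kss}
Let $V$ be a toric Fano variety of dimension $n\geq2$ with $-K_V\sim rH$, where $H$ is an ample Cartier divisor. For $2\leq d<r$, a general member of $|dH|$ is K-semistable if and only if $\delta(V)\geq\frac{(n+1)(r-d)}{nr}$.
\end{theorem}

\begin{proof}
Let $P$ be the polytope of $H$, with barycenter $\bar p$. Let $\sigma^\vee$ be the cone over $P\times\{1\}$, so that $Y$ is the cone over $(V,H)$ with its usual grading. Then $m_0=r(p_0,1)$, where $r(P-p_0)$ is the anticanonical polytope of $V$. Take $k=d$ and
$$f=\sum_{p}c_p\chi^{d(p,1)},$$
where $p$ runs over the lattice points of $P$ and the $c_p$ are algebraically independent over $\bQ$. These monomials have no common zero on $V$. By Bertini's theorem, $X_f=\{f=0\}\subset V$ is a Fano variety, and $C$ is the klt cone over it.

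Put $q=(n+1)(r-d)/n$. Then
$$t=\frac{nd}{r-d}>1,\qquad b=q(\bar p,1),\qquad r-q=d\Bigl(1-\frac1t\Bigr).$$
By Corollary \ref{cor: criterion} and Remark \ref{rmk: facts}(1), $X_f$ is K-semistable if and only if
\begin{equation}\label{eq: point}
p_0-\frac q{r-q}(\bar p-p_0)\in P.
\end{equation}
Let $v_\rho$ be the primitive generators of the rays of the fan of $V$. Then \eqref{eq: point} says $\frac q{r-q}\max_\rho\langle v_\rho,r(\bar p-p_0)\rangle\leq1$. By \cite{BJ20}, this maximum equals $\delta(V)^{-1}-1$. So \eqref{eq: point} is equivalent to $\delta(V)\geq q/r$.

If this inequality holds, a general member of $|dH|$ is K-semistable by openness. If it fails, $\xi_0$ does not minimize $\Phi$. A general member has the same Newton polytope as $f$, hence the same function $\Phi$. It is then K-unstable by Lemma \ref{lem: upper}.
\end{proof}

\begin{theorem}\label{thm: ks}
In the situation of Theorem \ref{thm: kss}, suppose that $V$ is smooth, $d\geq3$, and $\delta(V)>\frac{(n+1)(r-d)}{nr}$. Then a general member of $|dH|$ is K-stable.
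\end{theorem}

\begin{proof}
By openness, it suffices to treat the smooth K-semistable member $X=X_f$ of the previous proof. The point in \eqref{eq: point} is now interior to $P$. So the function $\psi$ in \eqref{eq: derivative} is positive outside $\bR\xi_1$.

\medskip
\textit{Step 1}. We show that $X$ is K-polystable. Otherwise, by Remark \ref{rmk: facts}(2), some $G$-invariant divisor $E$ with $\beta(E)=0$ induces a special degeneration of $X$ to a K-semistable Fano variety. Let $v_\epsilon$ be the multiple of $\deg+\epsilon\ord_E$ with log discrepancy $n$. It is of type II, and $\hvol(v_\epsilon)=\hvol(o,C)+o(\epsilon)$.

Define $\xi_E$ by $\langle\xi_E,m\rangle=\ord_E(\chi^m)$, where monomials are viewed as sections of multiples of $H$. The toric part of $v_\epsilon$ is proportional to $\xi_1+\epsilon\xi_E$. As $\epsilon\to0$, the invariants of $v_\epsilon$ satisfy $a\to t>1$ and
$$\alpha=\frac{n\epsilon\,\alpha_E}{r-d+\epsilon A_X(E)},\qquad\text{where }\alpha_E=A_X(E)-A(\xi_E)+\xi_E(f).$$
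Proposition \ref{prop: compare} gives $\alpha=o(\epsilon)$, so $\alpha_E=0$. Its vector $\xi'$ is then the toric part of $v_\epsilon$, and therefore $\Phi(\xi_1+\epsilon\xi_E)\leq\Phi(\xi_1)+o(\epsilon)$. Thus $\psi(\xi_E)\leq0$, and $\xi_E\in\bR\xi_1$. Since $|H|$ is base point free, $\xi_E=0$. But then $\alpha_E=A_X(E)>0$, a contradiction.

\medskip
\textit{Step 2}. We show that $\fg=H^0(X,T_X)$ is zero, which completes the proof. Since $T_V(-dH)=\Omega_V^{n-1}((r-d)H)$, Bott vanishing gives $H^1(T_V(-dH))=0$. Also $H^0(T_V(-dH))=0$ by \cite{Wah83}. So $\fg$ is the Lie algebra of the stabilizer of $X$ in $\Aut(V)$. This stabilizer is reductive by Step 1.

By \cite{Dem70}, $H^0(T_V)$ is the sum of the Lie algebra $\mathfrak t$ of the torus and one-dimensional root spaces. Each root takes the value $-1$ on some $v_\rho$, so the $G$-invariant part of $H^0(T_V)$ is $\mathfrak t$. As $P$ has full dimension, $\fg^G=\fg\cap\mathfrak t=0$.

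By reductivity, $\fg$ embeds $G$-equivariantly in the Lie algebra of the reductive quotient of $\Aut^0(V)$. The roots of this quotient take only the values $0,\pm1$ on the $v_\rho$. Since $d\geq3$, they define pairwise distinct characters of $G$. So the image of $\fg$ is a sum of root spaces. It contains no pair of opposite roots, because $\fg^G=0$. It is therefore the Lie algebra of a unipotent group, and reductivity forces $\fg=0$.
\end{proof}

\begin{example}
For $j\geq2$, let $V$ be the projective bundle of quotients of $\mO(1,0)^{\oplus j}\oplus\mO(0,1)^{\oplus j}$ over $\bP^{3j-1}\times\bP^{3j-1}$. Then $-K_V\sim 2jH$, where $H$ is the sum of the tautological class and the two hyperplane classes. The symmetries of the fan fix no nonzero vector, so $\delta(V)=1$. A general member of $|dH|$ is therefore K-semistable for $d=2$, and K\"ahler--Einstein for $3\leq d<2j$.
\end{example}

\begin{example}
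Let $Y=\bC^{n+1}$ with weights $w_0,\dots,w_n$. Let $f$ be as in Section \ref{sec: I}, of degree $d$, and put $I=\sum w_i-d$. By Corollary \ref{cor: criterion}, the cone $\{f=0\}$ is K-semistable if and only if $I<nd$ and
$$\Bigl(1-\frac I{nd}\Bigr)^{-1}\Bigl(1-\frac I{nw_0},\ \dots,\ 1-\frac I{nw_n}\Bigr)\in\Newt(f).$$
If $f$ contains a power of every variable, the second condition is the Lichnerowicz inequality $I\leq n\min_iw_i$. This agrees with \cite{LST22} for Brieskorn--Pham polynomials.
\end{example}

The toric structure enters through Lemma \ref{lem: toric} and the invariant vector field $\eta$. We do not know a substitute in general.

\begin{question}
Let $V$ be a K-semistable Fano variety with $-K_V\sim rH$ and $|H|$ base point free. Is a general member of $|dH|$ K-semistable for every $2\leq d<r$?
\end{question}

\end{document}
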